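# The spectrum of the Hodge Laplacian under lower curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lott's conjecture that a lower sectional curvature bound, an upper diameter bound and a lower volume bound give a uniform spectral gap for the Hodge Laplacian in every degree. In this class we also obtain two-sided bounds of Weyl order for all eigenvalues, and we show that the spectrum is continuous in the Gromov–Hausdorff topology. For 1-forms we prove that $\lambda_{1,1}\ge c(n,D)\operatorname{vol}(M)^{2n-1}$ whenever $\operatorname{Ric}\ge-(n-1)$ and $\operatorname{diam}M\le D$. This proves a conjecture of Honda and Mondino and bounds the rate at which eigenvalues can tend to zero in a collapse. Under Ricci bounds there is no such gap for 2-forms.

## 1. Introduction

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$. We write $\Delta=dd^*+d^*d$, and $\lambda_{p,1}\le\lambda_{p,2}\le\cdots$ for the *positive* eigenvalues of $\Delta$ on $p$-forms.

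For functions, a lower Ricci bound and a diameter bound give a spectral gap [LY1], and the spectrum is continuous under measured Gromov–Hausdorff convergence [CC2]. For forms, positive eigenvalues can tend to zero in a collapse [CoC]. Lott [L1] analyzed this phenomenon, assuming "for technical reasons" two-sided bounds on the sectional curvature. With only a lower bound, it was not known whether small eigenvalues require collapse at all.

### Previous results

Let $\mathcal M(n,D,v)$ be the class of $n$-manifolds with $\sec\ge-1$, $\operatorname{diam}\le D$ and $\operatorname{vol}\ge v$.

* Colbois and Courtois [CoC] proved a uniform gap in $\mathcal M(n,D,v)$ under the extra hypothesis $\sec\le1$. Explicit versions are in [CT, Ma]. A gap also follows from lower bounds on Ricci curvature and injectivity radius together with a diameter bound [L1]; see also [X1].
* Lott [L2] proposed that uniform eigenvalue bounds hold on all of $\mathcal M(n,D,v)$. This is known as Lott's conjecture and is recorded as open in [X2]. It would follow from a bi-Lipschitz version of Perelman's stability theorem, of which no proof has appeared. Lott [L3] proved upper eigenvalue bounds. He also constructed form Laplacians on Alexandrov spaces and proved that their resolvents are compact under a local bi-Lipschitz hypothesis.
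* Honda [H2] proved spectral convergence on 1-forms for noncollapsing sequences with two-sided Ricci bounds.
* Honda and Mondino [HM1, HM2] conjectured a uniform gap on 1-forms when $\operatorname{Ric}\ge-(n-1)$, $\operatorname{diam}\le D$ and $\operatorname{vol}\ge v$. They proved it for $n=4$ under a two-sided Ricci bound.
* Jammes [J] asks how fast small eigenvalues can decay relative to the volume. The lower bounds surveyed there assume two-sided sectional curvature bounds.

### New results

**Theorem 1.** *(a) There is $C=C(n,D,v)$ such that for all $M\in\mathcal M(n,D,v)$, $0\le p\le n$ and $j\ge1$,*
$$C^{-1}j^{2/n}\le\lambda_{p,j}(M)\le Cj^{2/n}.$$
*(b) If $M_i\in\mathcal M(n,D,v)$ converge to $X$ in the Gromov–Hausdorff topology, then in every degree the eigenvalues of $M_i$ converge, with multiplicity, to those of the Hodge Laplacian $\Delta^X$ defined in Section 5.*

**Theorem 2.** *If $\operatorname{Ric}\ge-(n-1)$ and $\operatorname{diam}M\le D$, then*
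$$\lambda_{1,1}(M)\ge c(n,D)\operatorname{vol}(M)^{2n-1}.$$

Theorem 1(a) proves Lott's conjecture, and Theorem 2 proves the Honda–Mondino conjecture. We do not claim that the exponent $2n-1$ is optimal. Section 7 shows that Theorem 2 has no analogue for 2-forms, even for noncollapsed Einstein metrics on $S^6$.

Theorem 1 follows from two more general statements. The first involves no curvature.

**Definition.** Let $A\ge2$. We call $M$ *$A$-regular* if $\operatorname{vol}M\le A$ and, for all $x\in M$ and $0<r\le1/A$:

* (R1) $A^{-1}r^n\le\operatorname{vol}B(x,r)\le Ar^n$;
* (R2) the inclusion $B(x,r)\to B(x,Ar)$ is null-homotopic.

**Theorem 3.** *There is $C=C(n,A)$ such that on every $A$-regular $n$-manifold:*

*(a) every smooth exact form $\omega$ is the distributional differential of a continuous form $\theta$ with $\|\theta\|_q\le C\|\omega\|_q$ for all $1\le q\le\infty$;*

*(b) $C^{-1}j^{2/n}\le\lambda_{p,j}\le Cj^{2/n}$ for all $p$ and $j$.*

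**Theorem 4.** *Let $M_i$ be $A$-regular $n$-manifolds with $\operatorname{Ric}\ge-(n-1)$, converging to $X$ in the Gromov–Hausdorff topology. Then $\Delta^X$ has compact resolvent, $\lambda_{p,j}(M_i)\to\lambda_{p,j}(X)$ for all $p,j$, and $\dim\ker\Delta_p^X=b_p(M_i)$ for large $i$.*

Grove and Petersen [GP] (see also [GPW]) proved that there are $r_0,R>0$, depending only on $n,D,v$, such that every ball of radius $r\le r_0$ in $M\in\mathcal M(n,D,v)$ contracts inside the concentric ball of radius $Rr$. Together with the Bishop–Gromov inequality, this shows that all members of $\mathcal M(n,D,v)$ are $A(n,D,v)$-regular. Hence Theorems 3 and 4 imply Theorem 1.

### Methods

For functions, the Poincaré inequality under (R1) and (R2) is a theorem of Semmes [S]. For forms we construct, at every scale $t$, a form Poincaré dual to the diagonal of $M\times M$, of size $O(t^{-n})$ and supported within $O(t)$ of the diagonal. The construction makes the classical methods of acyclic carriers and Whitney forms quantitative. Topology tells us only that certain integer linear systems are solvable. Because those systems have bounded size, they have bounded solutions. The passage to spectral convergence follows the pattern of Kuwae–Shioya [KS].

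The proof of Theorem 2 is independent of this. A coexact 1-form with a very small eigenvalue defines a metric on $M\times S^1$ with very long fibers, whose Ricci curvature is bounded below in an averaged sense. An entropy version of Bishop's inequality (compare [N]) shows that heat cannot fill these fibers. A gap for magnetic Laplacians, combined with the commutativity of $S^1$, shows that it must.

## 2. Bounded cochains

In Sections 2–4, $M$ is $A$-regular. Constants $C$ depend only on $n$ and $A$, and "small" means smaller than a constant of this kind. We assume $M$ oriented until the end of Section 3.

By (R1), for small $s$ an $s$-separated set has at most $C(R/s)^n$ points in any ball of radius $R\ge s$. A maximal such set has between $C^{-1}s^{-n}$ and $Cs^{-n}$ points.

A *$q$-cochain* is an arbitrary function $c:M^{q+1}\to\mathbb R$. Its coboundary is
$$\delta c(x_0,\dots,x_{q+1})=\sum_i(-1)^ic(x_0,\dots,\widehat{x_i},\dots,x_{q+1}).$$
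An identity holds *at scale $s$* if it holds on all tuples of diameter less than $s$. We say that $c$ is *supported in* $B$ if it vanishes unless all entries lie in $B$. We use three tools.

**Singular chains.** Let $\mathsf v$ send a singular simplex to its tuple of vertices. Singular simplices of diameter less than $s$ compute the cohomology of $M$ and of every pair $(M,U)$ with $U$ open. So a cocycle $c$ at scale $s$ defines a class $[c\circ\mathsf v]$. In degree $n$, write $\langle c\rangle$ for its value on $[M]$. This is an integer if $c$ is integer-valued.

Conversely, (R2) and induction on $q\le n+1$ give a singular simplex $S(x_0,\dots,x_q)$ for each tuple of small diameter. These simplices are compatible with faces and satisfy
$$\mathsf vS=\mathrm{id},\qquad \operatorname{diam}S(x_0,\dots,x_q)\le A_1\operatorname{diam}\{x_0,\dots,x_q\},$$
where $A_1=A_1(n,A)\ge1$. They are merely continuous.

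**Nets.** Let $Y$ be a maximal $s$-separated set, and choose $\pi:M\to Y$ with $d(x,\pi x)<s$. The prism operator
$$hc(x_0,\dots,x_{q-1})=\sum_i(-1)^ic(\pi x_0,\dots,\pi x_i,x_i,\dots,x_{q-1})$$
satisfies
$$c-\pi^*c=\delta hc+h\delta c.\tag{2.1}$$
If $c$ is a cocycle at scale $3s$, the last term vanishes at scale $s$.

**Linear algebra.** Consider linear systems in at most $N$ unknowns whose coefficients are integers of absolute value at most $N$. Up to repeated rows, there are finitely many coefficient matrices. Hence the solution space of a homogeneous system is spanned by integer vectors of sup norm at most $C(N)$. Likewise, a solvable inhomogeneous system has a solution bounded by $C(N)$ times the sup norm of its right side.

**Lemma 2.1.** *For $x\in M$ and small $r$ there is an $n$-cocycle $c$ at scale $r$, supported in $B(x,Cr)$, with $|c|\le C$ and $\langle c\rangle=1$.*

*Proof.* Choose an integer singular cocycle $\gamma$ that vanishes on simplices missing $x$ and has $\gamma([M])=1$. Put $c_0=\gamma\circ S$ on tuples of diameter less than $3r$, and $c_0=0$ elsewhere. This is a cocycle at scale $3r$, supported in $B(x,3A_1r)$.

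On a very fine ordered triangulation of $M$, the simplices $S$ assemble to a map $M\to M$ that is uniformly close to the identity. This map has degree one, so $\langle c_0\rangle=1$.

Take $Y$ and $\pi$ with $s=r$. Let $\mathcal Z$ be the space of $n$-cochains on $Y$ that are supported in $B(x,3A_1r)$ and are cocycles at scale $3r$. It is spanned by integer cochains bounded by $C$. By (2.1), the functional $a\mapsto\langle\pi^*a\rangle$ takes the value 1 on $c_0|_Y\in\mathcal Z$. So it takes a nonzero integer value on one of these bounded integer cochains $a$. Set $c=\pi^*a/\langle\pi^*a\rangle$. ∎

**Lemma 2.2.** *For every $L\ge1$ there is $L'=L'(n,A,L)$ with the following property. Let $r\le1/L'$ and $0\le q\le n$. Let $c$ be a $q$-cocycle at scale $r/L$, supported in $B(x,Lr)$, with $|c|\le L$. If $q=n$, assume $\langle c\rangle=0$. Then $c=\delta b$ at scale $r/L'$, for some $b$ supported in $B(x,L'r)$ with $|b|\le L'$. For $q=0$ this means $c=0$.*

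*Proof.* Put $U=B(x,2Lr)$ and $U'=B(x,2ALr)$. The cocycle $c\circ\mathsf v$ defines a class in $H_c^q(U)$. By Poincaré duality, the map $H_c^q(U)\to H_c^q(U')$ is the map $H_{n-q}(U)\to H_{n-q}(U')$. For $q<n$ it is zero by (R2). For $q=n$ our class is already zero, since $U$ is connected and $\langle c\rangle=0$.

The class therefore vanishes in $H^q(M,M\setminus\overline{U'})$. If $q=0$, this says that $c=0$. Otherwise $c\circ\mathsf v=\delta\beta$ on singular simplices of diameter less than $r/L$, where $\beta$ vanishes on simplices missing $\overline{U'}$.

Let $s=r/(3A_1L)$. Put $b_0=\beta\circ S$ on tuples of diameter less than $3s$, and $b_0=0$ elsewhere. Then $\delta b_0=c$ at scale $3s$, and $b_0$ is supported in $B(x,3ALr)$.

Take $Y$ and $\pi$ for this $s$. Consider the equations "$\delta b_1=c$ at scale $3s$" for a cochain $b_1$ on $Y$ supported in $B(x,3ALr)$. They form an integer system of size bounded in terms of $n,A,L$, and $b_0|_Y$ solves it. So there is a solution $b_1$ bounded in terms of $n,A,L$. By (2.1), $b=\pi^*b_1+hc$ satisfies $\delta b=c$ at scale $s$. It has the required size and support. ∎

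## 3. A regularizing homotopy

**Proposition 3.1.** *For every small $t=2^{-m}$ there are linear operators $T_t$ and $K_t$ on smooth forms, of degrees $0$ and $-1$, with $T_t\omega$ smooth and $K_t\omega$ continuous, such that:*

*(a) $dT_t=T_td$, and $\omega=T_t\omega+dK_t\omega+K_td\omega$ as distributions.*

*(b) $\|T_t\omega\|_q\le C\|\omega\|_q$ and $\|K_t\omega\|_q\le Ct\|\omega\|_q$ for $1\le q\le\infty$.*

*(c) $T_t\omega$ is a linear combination of at most $Ct^{-n}$ fixed forms $\phi_0\,d\phi_1\wedge\dots\wedge d\phi_p$, with coefficients bounded by $Ct^{-n}\|\omega\|_1$. The functions satisfy $|\phi_i|+t|d\phi_i|\le C$. If $\operatorname{Ric}\ge-(n-1)$, they also satisfy $t^2|\Delta\phi_i|\le C$.*

### Step 1: Whitney forms at all scales

For small $r=2^{-m}$ choose a maximal $r$-separated set $V_m$. For $v\in V_m$ put $r_v=r$. Choose a smooth cutoff with values in $[0,1]$, equal to 1 on $B(v,r)$, compactly supported in $B(v,2r)$, and with gradient at most $C/r$. If $\operatorname{Ric}\ge-(n-1)$, choose it with Laplacian at most $C/r^2$ in absolute value [CC1, Theorem 6.33]. Dividing by the sum gives a partition of unity $\{\phi_v\}_{v\in V_m}$ with bounds of the same kind.

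Fix a smooth $\chi\ge0$, compactly supported in $(1/2,2)$, with $\sum_m\chi(2^mt)=1$. For $v\in V=\bigsqcup_mV_m$ put
$$\psi_v(x,t)=\chi(t/r_v)\phi_v(x).$$
For small $t_0$ this is a partition of unity on $M\times(0,t_0]$. It has bounded multiplicity, and $|d\psi_v|\le C/t$.

A *$k$-simplex* is an ordered tuple $\sigma=(v_0,\dots,v_k)$ in $V$, with repetitions allowed, such that the supports of the $\psi_{v_i}$ share a point $(x,t)$. Then $t/2<r_{v_i}<2t$ and $d(x,v_i)<4t$. Put
$$w_\sigma=\psi_{v_0}\,d\psi_{v_1}\wedge\dots\wedge d\psi_{v_k}.$$
Since $\sum\psi_v=1$ and $\sum d\psi_v=0$, every function $a$ on $k$-simplices satisfies
$$\sum_{\dim\sigma=k}a(\sigma)\,dw_\sigma=\sum_{\dim\sigma=k+1}(\delta a)(\sigma)\,w_\sigma.\tag{3.1}$$
For a cochain $c$ on $M$ put $Wc=\sum c(\sigma)w_\sigma$. Then $dW=W\delta$, and $Wc$ at height $t$ involves only tuples of diameter less than $8t$.

If $c$ is an $n$-cocycle at scale $8t$, then
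$$\int_{M\times\{t\}}Wc=\langle c\rangle.\tag{3.2}$$
This is the usual compatibility of Čech and de Rham cohomology. Here is a direct check.

By Stokes' theorem the left side is unchanged as $t$ decreases. Both sides vanish if $c$ is a coboundary at some scale. So both are functionals on the Alexander–Spanier group $H^n(M;\mathbb R)=\mathbb R$, and one example suffices.

Take an $n$-form $\vartheta$ of integral 1, compactly supported in a chart. On small tuples near its support, let $c$ be the integral of $\vartheta$ over the affine simplex, and let $c=0$ elsewhere. Then $\langle c\rangle=1$. In the chart, $\Phi_t=\sum_v\psi_v(\cdot,t)\,v$ has bounded derivative and tends uniformly to the identity. Freezing the coefficient of $\vartheta$ gives $Wc|_{M\times\{t\}}=\Phi_t^*\vartheta+O(t)$. The integral therefore tends to 1, which proves (3.2).

### Step 2: Dual cochains

We claim that there is $L=L(n,A)$ with the following property. To each $k$-simplex $\sigma=(v_0,\dots,v_k)$ with $k\le n+1$ and $r=r_{v_0}$ small, one can assign an $(n-k)$-cochain $c_\sigma$, supported in $B(v_0,Lr)$, such that
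$$|c_\sigma|\le L,\qquad\delta c_\sigma=c_{\partial\sigma}\ \text{ at scale }r/L,\qquad\langle c_v\rangle=1\ \text{ for }v\in V.\tag{3.3}$$
Here $c_{\partial\sigma}=\sum_i(-1)^ic_{\partial_i\sigma}$. By convention $c_{\partial v}=0$, and $c_\sigma=0$ when $k=n+1$.

For $k=0$ use Lemma 2.1. Suppose the cochains are defined in dimensions below $k$. The vertices of $\sigma$ have comparable scales and lie within $16r$ of one another. So $c_{\partial\sigma}$ is bounded by $C$ and supported in $B(v_0,Cr)$. It is a cocycle at scale $r/C$, because $\partial^2=0$. For $k=1$ we also have $\langle c_{\partial\sigma}\rangle=1-1=0$.

Lemma 2.2 now supplies $c_\sigma$. For $k=n+1$ it says that $c_{\partial\sigma}=0$. The constants are enlarged only $n+1$ times, which proves the claim.

### Step 3: The kernel

Let $\eta_\sigma$ be the pullback of $Wc_\sigma$ under $(y,t)\mapsto(y,t/(16L))$. For $r_{v_0}/2<t<2r_{v_0}$, (3.2) and (3.3) give
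$$d\eta_\sigma=\eta_{\partial\sigma},\qquad|\eta_\sigma|\le Ct^{k-n},\qquad\int_{M\times\{t\}}\eta_{v_0}=1.\tag{3.4}$$
After decreasing $t_0$, define an $n$-form on $M\times M\times(0,t_0]$ by
$$\tau(x,y,t)=\sum_{k=0}^n\epsilon_k\sum_{\dim\sigma=k}w_\sigma(x,t)\wedge\eta_\sigma(y,t),\qquad\epsilon_k=(-1)^{k(k-1)/2}.$$

This form is closed. Indeed, by (3.1) and (3.4), for $1\le k\le n$ the term $w_\sigma\wedge\eta_{\partial\sigma}$ with $\dim\sigma=k$ occurs in $d\tau$ with coefficient $\epsilon_{k-1}+(-1)^k\epsilon_k=0$. For $k=0$ and $k=n+1$ we have $\eta_{\partial\sigma}=0$.

Moreover $|\tau|\le Ct^{-n}$, and $\tau$ vanishes where $d(x,y)>Ct$.

### Step 4: The operators

Integrate over $y$, with the $y$-differentials placed last, to obtain a form on $M\times(0,t_0]$:
$$\mathcal E\omega=\int_y\omega(y)\wedge\tau(x,y,t).$$
Then $d\mathcal E=\mathcal Ed$ and $\mathcal E1=\sum\psi_v=1$. Also
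$$|\mathcal E\omega|(x,t)\le Ct^{-n}\int_{B(x,Ct)}|\omega|.\tag{3.5}$$
Define
$$T_t\omega=\mathcal E\omega|_{M\times\{t\}},\qquad K_t\omega=-\int_0^t(\iota_{\partial_s}\mathcal E\omega)|_{M\times\{s\}}\,ds.$$
The integral converges uniformly. Part (b) follows from (3.5), (R1) and Schur's test.

By Cartan's formula, (a) holds once we know that $T_s\omega\to\omega$ as distributions when $s\to0$. For a smooth function $f$, the bounds on $\tau$ show that $T_s(f\omega)-fT_s\omega\to0$ uniformly. Since $T_s1=1$, this settles degree zero. In positive degree every form is a finite sum of terms $f\,d\alpha$, and by induction on the degree,
$$T_s(f\,d\alpha)=f\,dT_s\alpha+o(1)\longrightarrow f\,d\alpha.$$

At $t=2^{-m}$ only vertices in $V_m$ contribute. For a $p$-form $\omega$,
$$T_t\omega=\sum_\sigma a_\omega(\sigma)\,\phi_{v_0}d\phi_{v_1}\wedge\dots\wedge d\phi_{v_p},\qquad a_\omega(\sigma)=\pm\int_{M\times\{t\}}\omega\wedge\eta_\sigma,\tag{3.6}$$
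where the sign depends only on $n$ and $p$. This proves (c).

Finally, suppose $M$ is not orientable, and let $\varpi:\widetilde M\to M$ be the orientation cover. Balls of radius at most $1/A$ are evenly covered, by (R2). Hence $\widetilde M$ is $2A^2$-regular. The operators $\frac12\varpi_*\widetilde T_t\varpi^*$ and $\frac12\varpi_*\widetilde K_t\varpi^*$, where $\varpi_*$ sums over the sheets, satisfy (a)–(c). ∎

## 4. Proof of Theorem 3

**Primitives.** We may assume that $M$ is oriented, since a primitive on the orientation cover can be averaged. Fix an admissible $t=2^{-m}$ depending only on $n$ and $A$.

If $\omega$ is exact, Stokes' theorem and (3.4) show that $a_\omega$ in (3.6) is a coboundary on the simplices with vertices in $V_m$. There are at most $C$ such vertices. So $a_\omega=\delta b$ with
$$\max|b|\le C\max|a_\omega|\le C\|\omega\|_1.$$
By Proposition 3.1 and (3.1), the form
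$$\theta=K_t\omega+\sum b(\sigma)\,w_\sigma|_{M\times\{t\}}$$
satisfies $d\theta=\omega$ and $\|\theta\|_q\le C\|\omega\|_q$. This proves (a).

**Lower bounds.** For $0\le p<n$, let $\kappa_{p,j}$ be the eigenvalues on coexact $p$-forms. The positive spectrum in degree $p$ is the union of the coexact spectra in degrees $p$ and $p-1$. So it suffices to estimate $\kappa_{p,j}$.

A coexact form $\alpha$ has the least $L^2$ norm among the primitives of $d\alpha$. Thus (a) gives $\kappa_{p,1}\ge C^{-1}$.

The rank of $T_t$ is at most $Ct^{-n}$. If $j>Ct^{-n}$, the span of the first $j$ coexact eigenforms contains some $\alpha\ne0$ with $T_t\alpha=0$. Since $d^*\alpha=0$,
$$\|\alpha\|_2^2=\langle\alpha,K_td\alpha\rangle\le Ct\|\alpha\|_2\|d\alpha\|_2.$$
Hence $\kappa_{p,j}\ge C^{-1}t^{-2}$. For large $j$ choose $t$ comparable to $j^{-1/n}$. For the remaining $j$ use the bound on $\kappa_{p,1}$.

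**Upper bounds.** Fix a small $t=2^{-m}$. The identity $\int\eta_v=1$ in (3.4) is a sum of at most $C$ terms with bounded coefficients. So for every $x\in M$ there are smooth functions $f_0,\dots,f_n$, compactly supported in $B=B(x,Ct)$, with
$$|f_i|\le1,\qquad|df_i|\le C/t,\qquad\Big|\int_Bf_0\,df_1\wedge\dots\wedge df_n\Big|\ge C^{-1}.$$
In the nonorientable case, take them from one sheet of the orientation cover.

Put $\alpha_B=f_0\,df_1\wedge\dots\wedge df_p$ and $\beta_B=df_{p+1}\wedge\dots\wedge df_n$. Every closed $p$-form $\zeta$ has $\int_B\zeta\wedge\beta_B=0$, and $\|\beta_B\|_2\le Ct^{p-n/2}$. Therefore, for $a\in\mathbb R$,
$$\|a\alpha_B-\zeta\|_{L^2(B)}\ge C^{-1}|a|\,t^{n/2-p},\qquad\|d\alpha_B\|_2\le Ct^{n/2-p-1}.$$

Choose at least $C^{-1}t^{-n}$ disjoint such balls. The coexact projection is injective on the span of the corresponding $\alpha_B$, and the Rayleigh quotient on its image is at most $Ct^{-2}$. The min–max principle gives $\kappa_{p,j}\le Cj^{2/n}$. ∎

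## 5. Proof of Theorem 4

The $M_i$ have bounded diameter and volume bounded below. By [CC2], their volume measures converge to $\mathcal H^n$ on $X$. The space $X$ has a measurable Euclidean cotangent bundle, generated by differentials of Lipschitz functions.

Define $d$ on $X$ by taking as its graph the $L^2$ closure of the span of the pairs
$$(f_0\,df_1\wedge\dots\wedge df_p,\ \ df_0\wedge df_1\wedge\dots\wedge df_p),\qquad f_a\in\operatorname{Lip}(X).\tag{5.1}$$
Step 1 below shows that this is a graph. Thus $d$ is closed and densely defined, and $d^2=0$. Put $\Delta^X=dd^*+d^*d$. This operator depends only on $X$; compare [L3].

We use the standard theory of $L^2$ convergence of tensor fields under a lower Ricci bound [H1, AH]. Call a sequence of smooth functions $f^i$ on $M_i$ *tame* if $\|f^i\|_\infty$, $\|df^i\|_\infty$ and $\|\Delta f^i\|_2$ are bounded. We need the following facts.

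* **(C1)** An $L^2$-bounded sequence of forms has a weakly convergent subsequence, and norms are weakly lower semicontinuous. Strong convergence is weak convergence together with convergence of norms. The inner products of a weakly and a strongly convergent sequence converge.
* **(C2)** If tame sequences $f^i_a$ converge uniformly to $f_a$, then $f^i_0\,df^i_1\wedge\dots\wedge df^i_p$ converges strongly to $f_0\,df_1\wedge\dots\wedge df_p$.
* **(C3)** Let $f\in\operatorname{Lip}(X)$ and let $P_s$ be the heat semigroup. For $s>0$, $P_sf$ is the uniform limit of a tame sequence. As $s\to0$, $P_sf\to f$ uniformly and in $W^{1,2}$, with bounded Lipschitz constants.

Below, all forms on $M_i$ are smooth, all norms are $L^2$ norms, and we pass to subsequences freely.

**Step 1: approximation.** A *test form* is a finite sum of forms $f_0\,df_1\wedge\dots\wedge df_p$ built from functions of the type $P_sf$. Test forms are dense in $L^2$. Each test form $\gamma$ is the strong limit of forms $\gamma_i$ built from tame sequences. Bochner's inequality
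$$\|\operatorname{Hess}f\|^2\le\|\Delta f\|^2+(n-1)\|df\|^2$$
shows that $\|d^*\gamma_i\|$ is bounded.

By (C2), (C3) and a diagonal argument, every pair $(\alpha,\beta)$ in the closed span of (5.1) is a strong limit of pairs $(\alpha_i,d\alpha_i)$. If $\alpha=0$, then $\langle\beta,\gamma\rangle=\lim\langle\alpha_i,d^*\gamma_i\rangle=0$ for all test forms $\gamma$. So $\beta=0$, and $d$ is well defined.

**Step 2: compactness.** *Suppose $\alpha_i\to\alpha$ and $d\alpha_i\to\beta$ weakly. Then $\alpha\in\operatorname{dom}d$ and $d\alpha=\beta$. If also $d^*\alpha_i=0$, then $\alpha_i\to\alpha$ strongly.*

Use Proposition 3.1(c), the Arzelà–Ascoli theorem and (C2). They let us assume that, for every small dyadic $t$, the pairs $(T_t\alpha_i,dT_t\alpha_i)$ converge strongly to a pair $(\alpha^t,d\alpha^t)$ in the span of (5.1). By Proposition 3.1(a) and (b), these pairs are bounded independently of $t$.

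For a test form $\gamma$,
$$|\langle\alpha_i-T_t\alpha_i,\gamma_i\rangle|\le|\langle K_t\alpha_i,d^*\gamma_i\rangle|+|\langle K_td\alpha_i,\gamma_i\rangle|=O(t),$$
uniformly in $i$. The same estimate holds for $d\alpha_i$. Hence $(\alpha^t,d\alpha^t)\to(\alpha,\beta)$ weakly as $t\to0$. The graph of $d$ is weakly closed, which proves the first assertion.

If $d^*\alpha_i=0$, then $\|\alpha_i\|^2=\langle\alpha_i,T_t\alpha_i\rangle+O(t)$. Let $i\to\infty$ and then $t\to0$. This gives $\|\alpha_i\|\to\|\alpha\|$.

**Step 3: closed and coexact forms.** Let $Z=\ker d$ in degree $p$ on $X$. By Step 2, weak limits of closed forms lie in $Z$.

Conversely, approximate $\zeta\in Z$ by forms $\zeta_i$ as in Step 1. By Theorem 3, the coexact part of $\zeta_i$ has norm at most $C\|d\zeta_i\|\to0$. So $\zeta$ is a strong limit of closed forms. It follows that weak limits of coexact forms lie in $Z^\perp$.

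Now let $\alpha\in Z^\perp\cap\operatorname{dom}d$, with approximants $\alpha_i$ from Step 1. Their closed parts $\zeta_i$ satisfy $\|\zeta_i\|^2=\langle\zeta_i,\alpha_i\rangle\to0$. So we may take the $\alpha_i$ to be coexact.

**Step 4: positive eigenvalues.** By Theorem 3, we may assume $\kappa_{p,j}(M_i)\to\kappa_j$ for every $j$, where $0<\kappa_j\to\infty$. By Steps 2 and 3, orthonormal coexact eigenforms converge strongly to orthonormal forms $e_j\in Z^\perp\cap\operatorname{dom}d$, and their differentials converge weakly.

For $\alpha\in Z^\perp\cap\operatorname{dom}d$, passing to the limit along coexact approximants gives
$$\langle de_j,d\alpha\rangle=\kappa_j\langle e_j,\alpha\rangle,\qquad\|\alpha\|^2-\sum_{j<J}\langle\alpha,e_j\rangle^2\le\frac{\|d\alpha\|^2}{\kappa_J}.$$
Thus $(e_j)$ is an orthonormal basis of $Z^\perp$ consisting of eigenforms of $d^*d$. The forms $de_j/\sqrt{\kappa_j}$ are an orthonormal eigenbasis of $\overline{\operatorname{im}d}$ in degree $p+1$.

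**Step 5: harmonic forms.** By Proposition 3.1(a), $T_t$ is injective on harmonic forms. So $b_p(M_i)$ is bounded, and we may assume it constant. By Steps 1 and 2, orthonormal bases of harmonic forms converge strongly to an orthonormal family in $\ker\Delta^X_p=Z\cap(\operatorname{im}d)^\perp$.

Suppose $\zeta\in\ker\Delta_p^X$ is orthogonal to this family. Approximate it strongly by closed forms $h_i+d\theta_i$, with $h_i$ harmonic and $\theta_i$ coexact. Then $h_i\to0$, and $\theta_i$ is bounded by Theorem 3. Step 2 gives $\zeta\in\operatorname{im}d$, so $\zeta=0$.

Thus $\Delta^X$ has compact resolvent, and every subsequence has a further subsequence along which the conclusions hold. The limits depend only on $X$, so the conclusions hold for the whole sequence. ∎

## 6. Proof of Theorem 2

In this section $\operatorname{Ric}\ge-(n-1)$ and $\operatorname{diam}M\le D$. Constants depend only on $n$ and $D$. **All integrals and norms use normalized volume measures.**

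Exact 1-forms have the positive spectrum of functions, which is bounded below [LY1]. If $n=2$, the same holds for coexact 1-forms, by Hodge duality on the orientation cover. Since $\operatorname{vol}M\le C$, it remains to treat $n\ge3$ and a coexact eigenform
$$\Delta\omega=\lambda\omega,\qquad\|\omega\|_2=1,\qquad0<\lambda\le\lambda_0,$$
where $\lambda_0(n,D)\le1$ is as small as we wish.

We use standard estimates for the heat semigroup $P_s$ on functions and its kernel $p_s$ [LY2, BGL]:
$$p_s\le Cs^{-n/2}\quad(s\le2),\qquad C^{-1}\le p_s\le C\quad(s\ge1),\tag{6.1}$$
and, for $s\le1$,
$$|dP_sf|\le CP_s|df|,\qquad\|dP_sf\|_\infty\le\frac{C}{\sqrt s}\|f\|_\infty,\qquad\|P_sf-f\|_\infty\le C\sqrt s\,\|df\|_\infty.\tag{6.2}$$

Put $F=d\omega$, so that $\|F\|_2^2=\lambda$ and $d^*F=\lambda\omega$. Bochner's formula gives
$$\partial_sP_s|\omega|^2\ge2P_s|\nabla\omega|^2-2nP_s|\omega|^2.$$
Dropping the gradient term shows that $|\omega|^2\le e^{2n}P_1|\omega|^2\le C$. Integrating the full inequality then gives the pointwise bounds
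$$|\omega|\le C,\qquad\int_0^1P_s|F|^2\,ds\le C.\tag{6.3}$$

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Give $N=M\times\mathbb T$ the metric
$$g+\ell^2(d\theta-\omega)^2,\qquad\ell=\lambda^{-1/(2n-2)}.$$
Since $n\ge3$, we have $\ell\ge1$ and $\ell^4\lambda\le1$. Our goal is an upper bound for $\ell$.

Write $\mathsf D_j=\nabla_j+\omega_j\partial_\theta$ for the horizontal derivative. On $N$,
$$|df|^2=|\mathsf Df|^2+\ell^{-2}|\partial_\theta f|^2,\qquad\Delta_N=\mathsf D^*\mathsf D-\ell^{-2}\partial_\theta^2.$$
Commuting derivatives, and summing over $j$, gives
$$\mathsf D_j\mathsf D_j\mathsf D_if=\mathsf D_i\mathsf D_j\mathsf D_jf+\operatorname{Ric}_{ij}\mathsf D_jf+2F_{ji}\mathsf D_j\partial_\theta f-\lambda\omega_i\partial_\theta f.\tag{6.4}$$
On the Fourier mode $u(x)e^{ik\theta}$, the operator $\mathsf D^*\mathsf D$ is the magnetic Laplacian $(d+ik\omega)^*(d+ik\omega)$. Let $E_k$ be its lowest eigenvalue.

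### 6.1. A magnetic gap

**Lemma 6.1.** *If $\lambda_0$ is small, there is $\eta=\eta(n,D)\in(0,1]$ such that $E_k\ge\eta$ for $1\le|k|\le\ell$.*

*Proof.* Suppose $E=E_k\le1$. Let $u$ be a ground state with $\|u\|_2=1$, and put $\alpha=du+iku\omega$. Then $\|\alpha\|_2^2=E$.

Kato's inequality and (6.1) give $|u|\le C$. Since $d^*\omega=0$, the eigenvalue equation gives $|\Delta u|\le C(|k||du|+k^2)$. Apply (6.2) to $u=P_su+\int_0^sP_\sigma\Delta u\,d\sigma$:
$$\|du\|_\infty\le Cs^{-1/2}+Cs^{1/2}\big(|k|\,\|du\|_\infty+k^2\big).$$
Taking $s$ to be a small multiple of $k^{-2}$ gives $\|du\|_\infty\le C|k|$. By (6.2), we can therefore fix $s=c\,k^{-2}\le1$, with $c=c(n,D)$, such that
$$\big\|P_s|u|-|u|\big\|_\infty\le\tfrac14.\tag{6.5}$$

By (6.4) and Kato's inequality, $\Delta|\alpha|\le n|\alpha|+R$ weakly, where
$$R=2|k||F||\alpha|+|k|\lambda|\omega||u|,\qquad\|R\|_1\le2|k|\sqrt\lambda\,(\sqrt E+\sqrt\lambda).$$
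Thus $|\alpha|\le C\big(P_1|\alpha|+\int_0^1P_\sigma R\,d\sigma\big)$. Applying $P_s$ and (6.1),
$$P_s|\alpha|\le C\sqrt E+Cs^{1-n/2}\|R\|_1\le C(\sqrt E+\sqrt\lambda),$$
because $|k|^{n-1}\sqrt\lambda\le1$.

Since $|d|u||\le|\alpha|$, (6.2) shows that $P_s|u|$ has oscillation at most $C(\sqrt E+\sqrt\lambda)$. Also $\max|u|\ge1$. If $E$ and $\lambda$ are sufficiently small, (6.5) now gives $|u|\ge1/4$ everywhere.

In that case $\operatorname{Im}(du/u)$ is a smooth closed form, so it is orthogonal to $\omega$. Therefore
$$|k|\le\|k\omega+\operatorname{Im}(du/u)\|_2=\|\operatorname{Im}(\alpha/u)\|_2\le4\sqrt E.$$
This is impossible if $E<1/16$. ∎

### 6.2. An entropy bound

Let $Q_s$ and $q_s(z,w)$ be the heat semigroup and heat kernel of $N$. Put
$$H(s)=-\iint q_s\log q_s.$$
For probability densities we write $\operatorname{KL}(a\|b)=\int a\log(a/b)$.

**Lemma 6.2.** *We have $H(1)\le C-\log(\ell\operatorname{vol}M)$, and $H'(s)\le C$ for $s\ge1$.*

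*Proof.* We first prove that, for every $w\in N$ and $s\le1$,
$$\int\frac{|d_wq_s(z,w)|^2}{q_s(z,w)}\,dz\le\frac{C\ell^2}{s}.\tag{6.6}$$

For smooth real $f$, put $f_s=Q_sf$, $b=\partial_\theta f$ and $b_s=Q_sb=\partial_\theta f_s$. By (6.4) and Kato's inequality,
$$(\partial_s+\Delta_N)|\mathsf Df_s|\le(n-1)|\mathsf Df_s|+2|F||\mathsf Db_s|+C|b_s|.\tag{6.7}$$
We also use the standard identity
$$Q_s(b^2)-(Q_sb)^2=2\int_0^sQ_\sigma|db_{s-\sigma}|^2\,d\sigma.\tag{6.8}$$
On functions pulled back from $M$, $Q_\sigma$ agrees with $P_\sigma$. So Cauchy–Schwarz, (6.3) and (6.8) give
$$\int_0^sQ_\sigma\big(|F||\mathsf Db_{s-\sigma}|\big)\,d\sigma\le C\big(Q_s(b^2)\big)^{1/2}.$$
Duhamel's formula for (6.7) now yields $|\mathsf Df_s|\le CQ_s|\mathsf Df|+C(Q_s(b^2))^{1/2}$. Since $|b|\le\ell|df|$,
$$|dQ_sf|^2\le C\ell^2Q_s|df|^2.$$
Insert this into (6.8), written for $f$. We obtain
$$|dQ_sf|^2\le C\ell^2s^{-1}Q_s(f^2).$$
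For a unit vector $e$ at $w$, apply this with $f(z)=\partial_e\log q_s(z,w)$. Both $\partial_eQ_sf(w)$ and $Q_s(f^2)(w)$ equal $\int(\partial_eq_s)^2/q_s\,dz$. Summing over an orthonormal basis proves (6.6).

Next let $Y$ be horizontal and let $U$ be the unit vertical vector. O'Neill's formulas [Be, Chapter 9] give
$$\operatorname{Ric}_N(Y,Y)=\operatorname{Ric}_M(Y,Y)-\tfrac{\ell^2}2|\iota_YF|^2,$$
$$|\operatorname{Ric}_N(Y,U)|=\tfrac\ell2|d^*F(Y)|,\qquad\operatorname{Ric}_N(U,U)\ge0.$$
Since $\ell|d^*F|\le C\ell\lambda\le C$, we have $\operatorname{Ric}_N\ge-C-\ell^2|F|^2$.

Put $I=H'=\iint|\nabla_w\log q_s|^2q_s$. Bochner's formula gives
$$I'=-2\iint\big(|\operatorname{Hess}\log q_s|^2+\operatorname{Ric}_N(\nabla\log q_s,\nabla\log q_s)\big)\,q_s.$$
Since $\iint q_s\,\Delta_N\log q_s=I$, the integral of the Hessian term is at least $I^2/(n+1)$. By (6.6), the term $\ell^2|F|^2$ contributes at most $C\ell^4\lambda/s\le C/s$. Hence
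$$I'\le-\frac2{n+1}I^2+C_0I+\frac{C_0}s\qquad(0<s\le1).$$
For every $a>0$, the function $\frac{n+1}{2(s-a)}+(n+3)C_0$ is a strict supersolution on $s>a$, and it is infinite at $s=a$. Comparing with it and letting $a\to0$ gives
$$I(s)\le\frac{n+1}{2s}+C\qquad(0<s\le1).\tag{6.9}$$

On the fixed manifold $N$, the short-time expansion of the heat kernel gives
$$H(s)=\tfrac{n+1}2\log(4\pi es)-\log\operatorname{vol}N+o(1)\qquad(s\to0).$$
Since $\operatorname{vol}N=2\pi\ell\operatorname{vol}M$, integrating (6.9) proves the bound on $H(1)$.

Finally,
$$H(s+t)-H(s)=\iint q_t(z,w)\operatorname{KL}\big(q_s(w,\cdot)\,\|\,q_{s+t}(z,\cdot)\big)\,dz\,dw.$$
Markov operators do not increase relative entropy, so this is nonincreasing in $s$. Thus $I(s)\le I(1)\le C$ for $s\ge1$. ∎

### 6.3. Densities on the circle

For a probability density $\nu$ on $\mathbb T$, write $h(\nu)=-\int\nu\log\nu\le0$ and $\nu_a=\nu(\cdot-a)$. Convolution does not decrease $h$.

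The next lemma combines a Ruzsa-type covering argument, the coupling proof of the Choquet–Deny theorem, and an entropy inequality of Kaimanovich and Vershik [KV]. Compare [T].

**Lemma 6.3.** *Let $0<\varepsilon<1/3$ and $B\ge1$. Let $\mu,\nu$ be positive continuous probability densities on $\mathbb T$ such that*
$$\nu\le\Lambda,\qquad|\hat\mu(k)|\le\varepsilon\ \ (k\ne0),\qquad h(\mu*\nu)\le\min\{h(\mu),h(\nu)\}+B.$$
*Then $h(\mu)\ge-24\varepsilon\log\Lambda-C(\varepsilon,B)$.*

*Proof.* **Covering.** We have
$$\int\operatorname{KL}(\nu_a\|\mu*\nu)\,\mu(a)\,da=h(\mu*\nu)-h(\nu)\le B.$$
So the set $G$ of those $a$ for which this relative entropy is at most $B/\varepsilon$ has $\mu(G)\ge1-\varepsilon$. By Jensen's inequality,
$$\langle\sqrt{\nu_a},\sqrt{\mu*\nu}\rangle\ge\gamma:=e^{-B/(2\varepsilon)}\qquad(a\in G).$$
Suppose $a_1,\dots,a_J\in G$ are such that the pairwise inner products of the $\sqrt{\nu_{a_j}}$ are less than $\gamma^2/2$. Then
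$$J^2\gamma^2\le\Big\|\sum_j\sqrt{\nu_{a_j}}\Big\|_2^2\le J+J^2\gamma^2/2,$$
so $J\le2/\gamma^2$. Choose a maximal such family. Every $a\in G$ is then of the form $a_j+b$ with $\langle\sqrt\nu,\sqrt{\nu_b}\rangle\ge\gamma^2/2$.

**An almost invariant density.** For such a $b$, put $\phi=\min(\nu,\nu_b)$. By Cauchy–Schwarz its mass $\beta$ is at least $\gamma^4/8$. Moreover
$$\nu\ge\phi*\tfrac12(\delta_0+\delta_{-b}).$$
So the convolution power $\nu^{*m}$ is a mixture of probability measures with the convolution factor $(\frac12(\delta_0+\delta_{-b}))^{*i}$, where $i$ is binomial with parameters $(m,\beta)$. This factor differs from its translate by $b$ by at most $2/\sqrt{i+1}$ in total variation norm. Since $\mathbb E(i+1)^{-1}\le(\beta m)^{-1}$,
$$\|\nu^{*m}-(\nu^{*m})_b\|_1\le2/\sqrt{\beta m}.$$

Let $\rho$ be the average of the $m^J$ translates of $\nu^{*m}$ by $\sum_jn_ja_j$, where $1\le n_j\le m$. Then $\|\rho-\rho_{a_j}\|_1\le2/m$. Choose $m=m(\varepsilon,B)$ so large that $\|\rho-\rho_a\|_1\le\varepsilon$ for all $a\in G$.

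**Lower bound for $h(\rho)$.** For $a\in G$ we have $\langle\sqrt\rho,\sqrt{\rho_a}\rangle\ge1-\varepsilon$. By Parseval's identity,
$$1-2\varepsilon\le\langle\mu*\sqrt\rho,\sqrt\rho\rangle\le\Big(\int\sqrt\rho\Big)^2+\varepsilon.$$
Thus $\int\sqrt\rho\ge1-3\varepsilon$, and $\int(\sqrt\rho-1)^2\le6\varepsilon$. On the set $\{\rho>4\}$ we have $\rho\le4(\sqrt\rho-1)^2$, so this set has $\rho$-mass at most $24\varepsilon$. Since $\rho\le\Lambda$,
$$h(\rho)\ge-\log4-24\varepsilon\log\Lambda.$$

**Upper bound for $h(\rho)$.** The increments
$$h(\mu*\nu^{*(i+1)})-h(\mu*\nu^{*i})=\int\operatorname{KL}\big((\mu*\nu^{*i})_a\,\|\,\mu*\nu^{*(i+1)}\big)\,\nu(a)\,da$$
are nonincreasing in $i\ge0$, and the first is at most $B$. Averaging $m^J$ translates adds at most $J\log m$ to the entropy. Hence
$$h(\rho)\le h(\nu^{*m})+J\log m\le h(\mu*\nu^{*m})+J\log m\le h(\mu)+mB+J\log m.$$
The two bounds prove the lemma. ∎

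### 6.4. End of the proof

By $\mathbb T$-invariance,
$$q_s\big((x,\theta),(y,\theta')\big)=p_s(x,y)\,\nu^s_{xy}(\theta'-\theta),$$
where $\nu^s_{xy}$ is a positive smooth probability density on $\mathbb T$. Let $p_s^k$ be the heat kernel of the $k$-th magnetic Laplacian. Then
$$p_s(x,y)\,|\hat\nu^s_{xy}(k)|=e^{-sk^2/\ell^2}|p_s^k(x,y)|.$$
The diamagnetic inequality $|p_s^k|\le p_s$ [HSU] gives, for $s\ge1$,
$$\nu^s_{xy}\le\sum_ke^{-k^2/\ell^2}\le3\ell.$$
For $s\ge2$ it also gives
$$|p_s^k(x,y)|\le e^{-(s-2)E_k}\|p_1(x,\cdot)\|_2\|p_1(y,\cdot)\|_2\le Ce^{-(s-2)E_k}.$$
Use Lemma 6.1 when $1\le|k|\le\ell$, and the factor $e^{-sk^2/\ell^2}$ when $|k|>\ell$. We obtain $|\hat\nu^s_{xy}(k)|\le Ce^{-\eta s}$ for all $k\ne0$.

Put $\varepsilon=1/(25(2n-1))$, and fix $s=s(n,D)\ge2$ so that this bound is at most $\varepsilon$.

Choose $(x,y,z)\in M^3$ at random with density $p_s(x,y)p_s(y,z)$. Set $\mu=\nu^s_{xy}$ and $\nu=\nu^s_{yz}$. Since $0\le\iint p_s\log p_s\le C$,
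$$H(s)\le\mathbb E\,h(\mu)=\mathbb E\,h(\nu)\le H(s)+C.\tag{6.10}$$
The semigroup law says that $\nu^{2s}_{xz}=\mathbb E[\mu*\nu\mid x,z]$. By concavity of $h$ and Lemma 6.2,
$$\mathbb E\,h(\mu*\nu)\le H(2s)+C\le H(s)+C.$$
So the nonnegative random variable $2h(\mu*\nu)-h(\mu)-h(\nu)$ has mean at most $C$.

By Markov's inequality, with probability at least $1-\varepsilon$ Lemma 6.3 applies with $B=C/\varepsilon$ and $\Lambda=3\ell$. On the remaining event we still have $h(\mu)\ge-\log(3\ell)$. Combining this with (6.10) and Lemma 6.2,
$$-25\varepsilon\log(3\ell)-C\le\mathbb E\,h(\mu)\le C-\log(\ell\operatorname{vol}M).$$
Therefore
$$\operatorname{vol}M\le C\ell^{-(1-25\varepsilon)}=C\ell^{-(2n-2)/(2n-1)}=C\lambda^{1/(2n-1)}.$$
This proves Theorem 2. ∎

## 7. Ricci bounds do not suffice in degree two

Honda and Mondino [HM2] ask whether sectional curvature can be replaced by Ricci curvature in the theorem of Colbois and Courtois. Böhm's Einstein metrics show that it cannot in general.

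**Proposition 7.1.** *There are metrics $g_i$ on $S^6$ with $\operatorname{Ric}=5g_i$, diameter at most $\pi$ and volume bounded below, such that $\lambda_{2,1}(g_i)\to0$.*

*Proof.* Böhm [Bö] constructed metrics $g_i=dt^2+a_i(t)^2g_{S^2}+b_i(t)^2g_{S^3}$ on $S^6$ with $\operatorname{Ric}=5g_i$. They satisfy $a_i\to\frac12\sin t$ and $b_i\to\frac1{\sqrt2}\sin t$, smoothly on compact subsets of $(0,\pi)$. This gives the volume bound. Myers' theorem gives the diameter bound.

For $f\in C_c^\infty(0,\pi)$, the form $f(t)\operatorname{vol}_{S^2}$ is coclosed. Its Rayleigh quotient is
$$\frac{\int f'^2\,b_i^3a_i^{-2}\,dt}{\int f^2\,b_i^3a_i^{-2}\,dt}\longrightarrow\frac{\int f'^2\sin t\,dt}{\int f^2\sin t\,dt}.$$
Logarithmic cutoffs at $0$ and $\pi$ make the right side arbitrarily small. Since $b_2(S^6)=0$, it follows that $\lambda_{2,1}(g_i)\to0$. ∎
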